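# Breaking the square-root barrier for Best Separable State

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Best Separable State problem asks for the largest acceptance probability of a measurement on $\mathbb C^d\otimes\mathbb C^d$ over product states. At constant additive error, the fastest known algorithms take time $\exp(\tilde O(\sqrt d))$, even with perfect completeness. We give a randomized algorithm that takes time $\exp(\tilde O(d^{4/9}))$ on every instance. We also show that all well-conditioned local optima can be listed in quasipolynomial time. Consequently, QMA(2) protocols with nondegenerate witnesses decide only languages in EXP.

## 1. Introduction

For an operator $0\preceq W\preceq I$ on $\mathbb C^d\otimes\mathbb C^d$, let
$$h_{\rm Sep}(W)=\max_{|a|=|b|=1}(a\otimes b)^*W(a\otimes b).$$
Approximating this number to additive error $\varepsilon$ is the *Best Separable State* problem. It is the optimization problem behind the class QMA(2), whose best known upper bound is NEXP.

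### Previous results

- Barak, Kelner and Steurer [BKS14] gave a quasipolynomial-time algorithm for nonnegative coefficients and highlighted the general case as a long-standing open problem. Brandão, Christandl and Yard [BCY11] had given one for one-way LOCC measurements.
- Barak, Kothari and Steurer [BKS17] obtained time $\exp(\tilde O(\sqrt d/\varepsilon^2))$ under the promise $h_{\rm Sep}(W)=1$. Anderson, Hopkins and Rajaraman [AHR26] and Jeronimo, Wu and Xu [JWX26a] improved this to $d^{O(\sqrt{d/\varepsilon})}$.
- Jeronimo, Wu and Xu [JWX26b] removed the promise, with time $\exp(\tilde O(\sqrt d/\varepsilon))$. The factor $\sqrt d$ in their de Finetti theorem is optimal.
- Under the Exponential Time Hypothesis, time $d^{\tilde\Omega(\log d)}$ is necessary [HM13].

Whether the $\sqrt d$ in the exponent can be reduced is posed as an open problem in [AHR26]. We show that it can.

### New results

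**Theorem 1.** There is a randomized algorithm that, given $0\preceq W\preceq I$ on $\mathbb C^d\otimes\mathbb C^d$ and $\varepsilon\in(0,1)$, runs in time
$$\exp\!\big(d^{4/9}\cdot{\rm poly}(\log d,1/\varepsilon)\big)$$
and with probability at least $2/3$ outputs a product state of value at least $h_{\rm Sep}(W)-\varepsilon$.

We work with the symmetric version of the problem. Let $H=\mathbb C^d$, and let $P$ project $H\otimes H$ onto the symmetric subspace. A *form* is a Hermitian operator $M=PMP$. We maximize
$$p_M(x)=(x\otimes x)^*M(x\otimes x)$$
over unit vectors. A local maximizer *has at most $n$ $\theta$-flat directions* if its Hessian, normalized as in Section 2, has at most $n$ eigenvalues below $\theta$ on $x^\perp$.

**Theorem 2.** Given a form with $\|M\|\le1$, an integer $n\ge0$, and $\theta,\varepsilon\in(0,1)$, a deterministic algorithm running in time
$$\exp\!\big((n+1)\,{\rm poly}(\log d,1/\theta,1/\varepsilon)\big)$$
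outputs a list of unit vectors with the following property. For every local maximizer $x$ of $p_M$ with at most $n$ $\theta$-flat directions, some listed $e$ has $|e^*x|^2\ge1-\varepsilon$.

**Corollary 3.**

(a) A form with $\|M\|\le1$ has, up to phase, at most $\exp({\rm poly}(\log d,1/\theta))$ local maximizers with no $\theta$-flat direction.

(b) Suppose a language has a QMA(2) verifier with the following property. On each yes-instance, some witness pair that meets the completeness bound is a local maximizer of the acceptance probability, and all but polynomially many eigenvalues of its Hessian have magnitude at least $1/{\rm poly}$. Then the language is in EXP.

Part (b) assumes nothing extra about no-instances. Thus, unless EXP = NEXP, any proof of QMA(2) = NEXP must use witnesses with superpolynomially many nearly flat directions.

We do not obtain a quasipolynomial algorithm for all instances, and QMA(2) ⊆ EXP remains open. Our proofs use complex scalars, and we make no claim about the variant restricted to real vectors.

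### The idea

Imagine holding $t$ copies of the unknown optimizer $x$. If a vector of statistics of $x$ can be estimated from these copies with total variance $v$, then a classical algorithm with no copies can list $\exp(\tilde O(t))$ candidates, one of which is within $\sqrt v$ of the truth.

The obvious estimator of the Hessian at $x$ has variance $d/t$. Given the Hessian, one Newton step estimates $x$, modulo the flat eigenspace, with variance $d/t^2$. This suggests the old threshold $t\approx\sqrt d$.

To do better, we add a small random perturbation to the objective. Afterwards, most directions that change the Hessian are directions in which $x$ is stiff. Running gradient descent inside the estimator removes the noise in those directions. The two variances become roughly $d/t^{5/4}$ and $d/t^{9/4}$. With $t\approx d^{4/9}$ we can then locate $x$ in a subspace of half the dimension, and recurse.

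The listing lemma builds on matrix multiplicative weights [AK07] and online learning of quantum states [ACHKN18]. The perturbation lemma is a convexity argument in the spirit of Aizenman and Wehr [AW90].

**Conventions.** $C$ denotes an absolute constant that may change from line to line. $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ the Hilbert–Schmidt norm. We treat Gaussian sampling, linear programming and eigendecomposition as exact polynomial-time operations. The estimates tolerate rounding to a number of bits polynomial in the running time.

## 2. Preliminaries

**Reduction to forms.** Given $W$, take $H=\mathbb C^d\oplus\mathbb C^d$. For $a$ in the first summand and $b$ in the second, let $\iota(a\otimes b)=(a\otimes b+b\otimes a)/\sqrt2$. Then $M=\iota W\iota^*$ is a form of norm at most 1, and
$$p_M(a\oplus b)=2(a\otimes b)^*W(a\otimes b).\tag{1}$$
On the unit sphere $|a|^2|b|^2\le1/4$. Hence $\max p_M=h_{\rm Sep}(W)/2$, and every unit $x$ yields a product state of value at least $2p_M(x)$. From now on $d=\dim H\ge2$.

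**Contractions.** Elements of $H$ are columns and elements of $H^*$ are rows. For $z\in H$ and $w\in H^*$, define the $d\times d$ matrix
$$M[z,w]=(w\otimes I)M(z\otimes I).$$
It is bilinear in $(z,w)$, and
$$M[z,w]z'=M[z',w]z,\qquad M[z,w]^*=M[w^*,z^*],\qquad P[z,w]=\tfrac12\big((wz)I+zw\big).$$

**The Hessian.** Let $x$ be a local maximizer of $p_M$ on the sphere, and put $N_0=p_M(x)P-M$. The function $p_{N_0}$ is nonnegative near $x$ in $H$ and vanishes at $x$. Expanding it gives $N_0[x,x^*]x=0$ and
$$p_{N_0}(x+u)=2\langle u,\mathbf Au\rangle+O(|u|^3),\tag{2}$$
where $\langle u,u'\rangle={\rm Re}\,u^*u'$ and
$$\mathbf Au=Au+N_0[x,u^*]x,\qquad A=2N_0[x,x^*].$$
We call $\mathbf A$ the Hessian. It is real-linear, symmetric and positive semidefinite. It kills $\mathbb Cx$, so it preserves the complex orthogonal complement $x^\perp$. Its complex-linear part $A$ satisfies
$$u^*Au=\tfrac12\langle u,\mathbf Au\rangle+\tfrac12\langle iu,\mathbf A(iu)\rangle\ \ge\ \tfrac12\langle u,\mathbf Au\rangle.\tag{3}$$

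## 3. Small variance gives a short list

For Hermitian $\nu\times\nu$ matrices $F_1,\dots,F_m$, with $\nu,m\ge2$, and a unit vector $\phi$, put
$$f_\alpha=\phi^*F_\alpha\phi,\qquad {\rm Var}(\phi)=\sum_\alpha|(F_\alpha-f_\alpha)\phi|^2.$$

**Lemma 4.** Let $v,R>0$, $\gamma\in(0,1]$, and $\ell=\log(2+R/(\gamma\sqrt v))$. In deterministic time $\exp(O(\gamma^{-4}\ell\log\nu\log m))$ one can compute a list in $\mathbb R^m$ that contains a point within $\gamma\sqrt v$ of $f$, for every $\phi$ with $|f|\le R$ and ${\rm Var}(\phi)\le v$.

*Proof.* We first recall a standard fact. Let $O_i$ be Hermitian matrices of norm at most 1, and let $\eta\in(0,1]$. Then there is a matrix $K$, a sum of at most $4\eta^{-2}\ln\nu$ terms $\pm\frac\eta2O_i$, such that $\varrho=e^K/{\rm Tr}\,e^K$ satisfies
$$|\phi^*O_i\phi-{\rm Tr}\,\varrho O_i|\le\eta\quad\text{for all }i.$$
Indeed, the potential $\ln{\rm Tr}\,e^K-\phi^*K\phi$ is nonnegative and equals $\ln\nu$ at $K=0$. If $O=\pm O_i$ has $\phi^*O\phi-{\rm Tr}\,\varrho O>\eta$, add $\frac\eta2O$ to $K$. By the Golden–Thompson inequality and $e^s\le1+s+s^2$ for $|s|\le1$, the potential drops by at least $\eta^2/4$.

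Now suppose we know $y$ with $|y-f|\le r$, where $r\ge\gamma\sqrt v$. We produce a list containing a point within $r/2$ of $f$.

Let $\omega$ range over a 4-wise independent sample space in $\{\pm1\}^m$ of size ${\rm poly}(m)$. Put $G_\omega=\sum_\alpha\omega_\alpha(F_\alpha-y_\alpha)$. Then
$$\mathbb E_\omega\,\phi^*G_\omega^2\phi=|f-y|^2+{\rm Var}(\phi)\le2r^2/\gamma^2.$$
Let $\bar G_\omega$ be $G_\omega$ with its eigenvalues clipped to $[-B,B]$, where $B=32r/\gamma^2$. Clipping changes a number $s$ by at most $s^2/B$, so
$$\mathbb E_\omega\big|\langle\omega,f-y\rangle-\phi^*\bar G_\omega\phi\big|\le r/16.$$

Apply the fact to the matrices $\bar G_\omega/B$ with $\eta=\gamma^2/512$, and enumerate all $m^{O(\gamma^{-4}\log\nu)}$ possible $K$. For one of them, the numbers $b_\omega={\rm Tr}\,\varrho\bar G_\omega$ satisfy
$$\mathbb E_\omega|\langle\omega,f-y\rangle-b_\omega|\le r/8.$$
For each $K$, use linear programming to find $a$ minimizing $\mathbb E_\omega|\langle\omega,a\rangle-b_\omega|$. For the right $K$ we get $\mathbb E_\omega|\langle\omega,y+a-f\rangle|\le r/4$.

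Four-wise independence and Hölder's inequality give $\mathbb E|\langle\omega,c\rangle|\ge|c|/\sqrt3$ for every $c$. Hence $|y+a-f|\le r/2$. Start from $y=0$, $r=R$, and repeat $O(\ell)$ times. ∎

## 4. Polynomial estimators

We use polynomials $X(z,w)$ in independent variables $z\in H$ and $w\in H^*$. Their values are linear maps between tensor powers of $H$, such as scalars, columns, rows and matrices. Put
$$X^\dagger(z,w)=X(w^*,z^*)^*.$$
We say $X$ has *charge* $c$ if in each monomial the $z$-degree minus the $w$-degree is $c$. An *estimator* is a polynomial $F$ with $d\times d$ matrix values, charge 0, and $F^\dagger=F$.

Fix a unit vector $x$. The *expansion of $X$ at $x$* is
$$X(x+\xi,\,x^*)=\sum_{a\ge0}X_a(\xi^{\otimes a}),\qquad\xi\in x^\perp.$$
Only $z$ varies here, and $wz=1$ throughout. If $X$ has values in ${\rm Hom}(E,E')$, we view $X_a$ as a linear map $(x^\perp)^{\otimes a}\otimes E\to E'$, symmetric in its first $a$ inputs. Define
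$$\|X\|_\rho=\sum_a\rho^a\|X_a\|,\qquad\|X\|_{2,\rho}=\sum_a\rho^a\|X_a\|_2.$$
For example, $\|\xi\|_\rho=\rho$ while $\|\xi\|_{2,\rho}=\rho\sqrt{d-1}$.

The coefficients of $XY$ are symmetrized sums of the maps $X_a\circ(I^{\otimes a}\otimes Y_b)$, and symmetrizing increases neither norm. The usual norm inequalities therefore give the following rules.

- **(R1)** $\|\cdot\|_\rho$ is submultiplicative under products and tensor products.
- **(R2)** $\|XY\|_{2,\rho}\le\|X\|_{2,\rho}\|Y\|_\rho$.
- **(R3)** For columns and $d\times d$ matrices, $\|X\|_\rho\le\|X\|_{2,\rho}\le\sqrt d\,\|X\|_\rho$. For rows and scalars the two norms are equal.
- **(R4)** If a fixed linear map $\Theta$ is applied to the values of a column or row $X$, then $\|\Theta X\|_{2,\rho}$ is at most both $\|\Theta\|\,\|X\|_{2,\rho}$ and $\|\Theta\|_2\,\|X\|_\rho$.

Rule (R3) holds because the coefficients have rank at most $d$ in the first case and at most 1 in the second.

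**Lemma 5.** Let $F$ be a given estimator of degree at most $t$, and let $v,R,\gamma,\ell$ be as in Lemma 4. In deterministic time $\exp(O(\gamma^{-4}\ell\,t\log^2d))$ one can compute a list of Hermitian matrices with the following property. For every unit $x$ with $\|F(x,x^*)\|_2\le R$ and
$$V_t(F,x):=\sum_{a\ge1}(a/t)^a\|F_a\|_2^2\le v,$$
some listed $Y$ has $\|Y-F(x,x^*)\|_2\le\gamma\sqrt v$.

*Proof.* Multiply the monomials of $F$ by powers of $wz$ to make $F$ homogeneous of bidegree $(t,t)$. This changes no expansion. Let $(E_\alpha)$ be an orthonormal basis of the Hermitian $d\times d$ matrices. There are unique operators $\hat F_\alpha$ on ${\rm Sym}^t(H)$ with
$$w^{\otimes t}\hat F_\alpha z^{\otimes t}={\rm Tr}\,E_\alpha F(z,w).$$
They are Hermitian because $F^\dagger=F$. For $\phi=x^{\otimes t}$, their expectations are the coordinates of $F(x,x^*)$.

The map $(x+\xi)^{\otimes t}\mapsto\big(\binom ta^{1/2}\xi^{\otimes a}\big)_a$ extends to a unitary from ${\rm Sym}^t(H)$ onto $\bigoplus_{a\le t}{\rm Sym}^a(x^\perp)$. Under it, the $a$-th component of the row $\phi^*\hat F_\alpha$ is the functional $\binom ta^{-1/2}{\rm Tr}\,E_\alpha F_a(\cdot)$. The component with $a=0$ is the expectation. Hence
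$${\rm Var}(\phi)=\sum_{a\ge1}\binom ta^{-1}\|F_a\|_2^2\le V_t(F,x).$$
Apply Lemma 4 with $\nu\le d^t$ and $m=d^2$. ∎

## 5. A random perturbation stiffens the optimizer

Let $\|M\|\le1$ and $\delta\in(0,1/4]$. Put $L=256\ln(2d)/\delta$. For Hermitian $Z$, let
$$M'=M+P(Z\otimes I)P,$$
so that $p_{M'}(x)=p_M(x)+x^*Zx$ on the sphere.

**Lemma 6.** In polynomial time one can sample $Z$ such that the following holds with probability at least $1/2$. We have $\|Z\|\le\delta$, and for every global maximizer $x$ of $p_{M'}$ and every $\eta>0$,
$${\rm Tr}\,(\mathbf A+\eta)^{-1}\le Ld,\qquad{\rm Tr}\,\mathcal J(\mathbf A+\eta)^{-1}\mathcal J^{\sf T}\le Ld.\tag{4}$$
Here $\mathbf A$ is the Hessian of $p_{M'}$ on the real vector space $x^\perp$, and $\mathcal Ju=M[u,x^*]+M[x,u^*]$.

*Proof.* Write $M=\sum_\alpha Z_\alpha\otimes E_\alpha$ with $Z_\alpha$ Hermitian. Then $\sum Z_\alpha^2={\rm Tr}_2M^2\preceq dI$ and $\sum E_\alpha^2=dI$. For a standard real Gaussian vector $g=(g_\alpha,g'_\alpha)_\alpha$, set
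$$Z=s\sum_\alpha(g_\alpha Z_\alpha+g'_\alpha E_\alpha),\qquad s=\frac{\delta}{8\sqrt{d\ln 2d}}.$$
For Hermitian $d\times d$ matrices $B_i$ one has $\mathbb E\|\sum g_iB_i\|\le(2\|\sum B_i^2\|\ln2d)^{1/2}$ [T15, Theorem 4.1.1]. Hence $\mathbb E\|Z\|\le\delta/4$.

Let $\Psi(x)=(M[x,x^*],\,xx^*)$, written in the basis $(E_\alpha)$. Then $x^*Zx=s\langle g,\Psi(x)\rangle$. So the optimal value
$$\mathcal V(g)=\max_{|x|=1}\big(p_M(x)+s\langle g,\Psi(x)\rangle\big)$$
is convex and Lipschitz. By Alexandrov's theorem it has a second-order Taylor expansion at almost every $g$.

Fix such a $g$ and a maximizer $x$. For $u\in x^\perp$, test the point $(x+\tau u)/|x+\tau u|$. By (2),
$$\mathcal V(g+\tau a)\ge\mathcal V(g)+\tau s\langle a,\Psi(x)\rangle+\tau^2\big(s\langle a,\Psi'u\rangle-2\langle u,\mathbf Au\rangle\big)+o(\tau^2),$$
where $\Psi'u=(\mathcal Ju,\ ux^*+xu^*)$. The first-order terms give $\nabla\mathcal V=s\Psi(x)$. Taking $u=\frac s4(\mathbf A+\eta)^{-1}\Psi'^{\sf T}a$ in the second-order terms gives
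$$\nabla^2\mathcal V\succeq\tfrac{s^2}4\,\Psi'(\mathbf A+\eta)^{-1}\Psi'^{\sf T}.\tag{5}$$

The second differences of $\mathcal V$ are nonnegative. Fatou's lemma and Gaussian integration by parts therefore give
$$\mathbb E\,{\rm Tr}\,\nabla^2\mathcal V\le\sum_i\mathbb E\,(g_i^2-1)\mathcal V=\mathbb E\langle g,\nabla\mathcal V\rangle\le\mathbb E\|Z\|\le\delta/4.$$
By Markov's inequality, with probability at least $1/2$ both $\|Z\|\le\delta$ and ${\rm Tr}\,\nabla^2\mathcal V\le\delta$. Now take traces in (5), using $\Psi'^{\sf T}\Psi'=\mathcal J^{\sf T}\mathcal J+2I$ and $4\delta/s^2=Ld$. ∎

## 6. Proof of Theorem 1

**Proposition 7.** Let $\|M\|\le1$, $d\ge6$ and $\delta\in(0,1/4]$. A randomized algorithm running in time $\exp(d^{4/9}{\rm poly}(\log d,1/\delta))$ lists subspaces of dimension at most $d/2$. With probability at least $1/2$, one of them contains a unit vector $x'$ with $p_M(x')\ge\max p_M-14\delta$.

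This implies Theorem 1. Put $\delta=\varepsilon/(28\log_2d)$. Run the proposition $\lceil\log_2(3\log_2d)\rceil$ times, restrict $M$ to each listed subspace, and recurse with the same $\delta$ and the same number of repetitions. In dimension below 6, optimize to error $\varepsilon/2$ over a net. Return the best vector found.

The recursion has depth at most $\log_2d$, which gives the stated running time. With probability at least $2/3$, some branch loses at most $14\delta$ per level, and so at most $\varepsilon$ in total. Finally apply (1), with $\varepsilon$ halved.

We now prove the proposition. Sample $Z$, assume the conclusion of Lemma 6, and fix a maximizer $x$ of $p_{M'}$. Then $p_M(x)\ge\max p_M-2\delta$. All expansions below are at this unknown $x$, but the polynomials themselves are known to the algorithm. Set
$$\beta=\lceil C_0Ld^{1/9}\rceil,\qquad t=\beta^4,\qquad\kappa=\sqrt{Ld}\;\beta^{-5/2},\qquad M_0=M[x,x^*].$$
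Here $C_0$ is a large absolute constant, and no constant $C$ depends on it.

Write $X\lesssim b$ if
$$\|X\|_\rho\le b\,e^{C\sigma}\quad\text{whenever }\rho=\sigma\beta^{-2}\text{ and }1\le\sigma\le\beta^2.$$
Write $X\lesssim_2b$ for the same bound on $\|X\|_{2,\rho}$. Thus $\xi\lesssim\beta^{-2}$.

If an estimator $F$ has degree at most $t/4$, then
$$F-F(x,x^*)\lesssim_2b\quad\Longrightarrow\quad V_t(F,x)\le Cb^2.\tag{6}$$
Indeed, the choice $\sigma=2\sqrt a$ gives $(a/t)^{a/2}\|F_a\|_2\le2^{-a}e^{C\sqrt a}\,b$.

### Step 1: gradient descent inside the estimator

Define the polynomials
$$\mu=(w\otimes w)M'(z\otimes z),\qquad N=\mu P-M',\qquad\Gamma=\big(N[z,w]z,\ wN[z,w]\big).$$
Define a linear operator on $H\oplus H^*$, depending polynomially on $(z,w)$, by
$$\mathcal H(h,k)=\big(2N[z,w]h+N[z,k]z,\ \ 2kN[z,w]+wN[h,w]\big).$$
These are the gradient and the Hessian. Iterate
$$q_0=0,\qquad q_{j+1}=q_j-\tfrac1{12}(\Gamma+\mathcal Hq_j).$$
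By induction, $q_j=(h_j,k_j)$ has degree at most $7j$, the column $h_j$ has charge 1, and $k_j=h_j^\dagger$. Since $\Gamma(x,x^*)=0$, every $q_j$ vanishes at $(x,x^*)$.

Put $(h,k)=q_\beta$ and
$$r=z+(I-zw)h,\qquad r^\dagger=w+k(I-zw).$$
In the expansion at $x$, write $r=x+u$ and $r^\dagger=x^*+u'$. Neither $u$ nor $u'$ has a constant term. Let $J$ be the linear map from $H\oplus H^*$ to matrices given by
$$J(h,k)=M[h,x^*]+M[x,k].$$

**Lemma 8.** We have
$$u\lesssim\beta^{-2},\qquad u'\lesssim\beta^{-1},\qquad J(u,u')\lesssim_2\kappa,\qquad M[u,u']\lesssim_2\kappa.$$

*Proof.* Let $N_0$ and $\mathcal H_0$ be the values of $N$ and $\mathcal H$ at $(x,x^*)$. Put $T=I-\mathcal H_0/12$. We have $\|N_0\|\le4$, so $\|\mathbf A\|\le12$.

*The linear part.* For $e\in H$, we have $\mathcal H_0(e,e^*)=(\mathbf Ae,(\mathbf Ae)^*)$. A real orthonormal eigenbasis $(e_i)$ of $\mathbf A$ therefore gives an orthonormal eigenbasis $(e_i,e_i^*)/\sqrt2$ of $\mathcal H_0$, with the same eigenvalues. In particular $0\preceq T\preceq I$. Also $J(e,e^*)=\mathcal Je$.

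Let $\Pi$ be the orthogonal projector onto $\{(h,k):x^*h=0,\ kx=0\}$. For $a\in[0,12]$,
$$(1-a/12)^{2j}\le\frac1{1+ja/6}\le\frac{13}{1+(j+1)a}.$$
So (4) with $\eta=1/(j+1)$ gives
$$\|J\Pi T^j\|_2^2\le\frac{13Ld}{j+1}.\tag{7}$$

Let $T_{\rm d}$ be the block-diagonal part of $T$ with respect to $H\oplus H^*$. It is a contraction. Each off-diagonal block of $T$ has Hilbert–Schmidt norm $|N_0(x\otimes x)|/12\le1/3$. Telescoping gives $\|T^j-T_{\rm d}^j\|_2\le j$. Thus every block of $T^j$ is a contraction, and the off-diagonal blocks have Hilbert–Schmidt norm at most $j$.

For a pair $q=(h,k)$ of expansions, define
$$|q|_-=\|h\|_\rho+\beta^{-1}\|k\|_\rho,\qquad|q|_+=\|h\|_\rho+\|k\|_\rho.$$
By (R1), (R3) and (R4), the column of $T^jq$ has norm at most $\|h\|_\rho+\|k\|_\rho$, and its row has norm at most $j\|h\|_\rho+\|k\|_\rho$. Hence
$$|T^jq|_-\le2|q|_+\qquad(0\le j\le\beta).\tag{8}$$

*The nonlinear part.* Since $x^*N_0[x,x^*]=0$ and $x^*\xi=0$, the expansion of $\mu$ has no linear term. It follows that the linear term of $\Gamma$ is $\mathcal H_0(\xi,0)$. Put
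$$\psi_j=q_j+(\xi,0),\qquad\chi_j=\Gamma-\mathcal H_0(\xi,0)+(\mathcal H-\mathcal H_0)q_j.$$
Then $\psi_{j+1}=T\psi_j-\chi_j/12$, so
$$\psi_j=T^j(\xi,0)-\tfrac1{12}\sum_{i<j}T^{j-1-i}\chi_i.\tag{9}$$

Let $a_j=|\psi_j|_-+\rho$, which is at least $|q_j|_-$. For $\rho\le1$, rule (R1) gives
$$|\chi_j|_+\le C\rho^2+C\rho\,|q_j|_+\le C\rho\beta\,a_j.$$
By (8) and (9), $a_j\le3\rho+C\rho\beta\sum_{i<j}a_i$. Therefore, for $j\le\beta$,
$$a_j\le3\rho(1+C\rho\beta)^j\le3\rho\,e^{C\sigma}.$$
So $h\lesssim\beta^{-2}$ and $k\lesssim\beta^{-1}$, and both components of $\chi_j$ are $\lesssim\beta^{-3}$, uniformly in $j$.

*Conclusion.* From the definition of $r$,
$$(u,u')=\Pi\psi_\beta-\big((x^*h)\,\xi,\ (k\xi)\,x^*\big).$$
Both entries of the last pair are $\lesssim\beta^{-3}$. This gives the bounds on $u$ and $u'$. By (R1) and (R3), the image of the last pair under $J$ is $\lesssim_2\sqrt d\,\beta^{-3}\le\kappa$, and so is $M[u,u']$. Finally, (7), (9) and (R4) give
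$$J\Pi\psi_\beta\ \lesssim_2\ \sqrt{\frac{Ld}\beta}\,\beta^{-2}+\sum_{j<\beta}\sqrt{\frac{Ld}{j+1}}\,\beta^{-3}\ \le\ 3\kappa.\qquad∎$$

### Step 2: learning the Hessian

The polynomial $F=M[r,r^\dagger]$ is an estimator of degree $O(\beta)\le t/4$. Its expansion is
$$F=M_0+J(u,u')+M[u,u'].$$
By Lemma 8 and (6), $V_t(F,x)\le C\kappa^2$. Apply Lemma 5 with $\gamma=1$ and $R=\sqrt d$. The resulting list contains a Hermitian $Y$ such that
$$\Delta=M_0-Y\quad\text{satisfies}\quad\|\Delta\|_2\le C\kappa.$$

The Lagrange condition at $x$ is
$$(2M_0+Z)x=\lambda x,\qquad\lambda=2p_M(x)+x^*Zx\in[-3,3].$$
Put $\theta=1/(60L)$. A grid of $O(1/(\delta\theta))$ points contains a $\hat\lambda$ with $|\hat\lambda-\lambda|\le\delta\theta$. The algorithm tries all pairs $(Y,\hat\lambda)$, and we follow a correct pair. Define
$$D=\lambda-4M_0-Z,\qquad\hat D=\hat\lambda-4Y-Z.$$
Let $V$ be the span of the eigenvectors of the known matrix $\hat D$ with eigenvalue at most $\theta$.

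**Claim.** $\dim V\le0.15\,d+1$.

For $e\perp x$, direct computation gives
$$e^*Ae=p_{M'}(x)|e|^2-2e^*M_0e-\tfrac12\big(x^*Zx\,|e|^2+e^*Ze\big)=\tfrac12e^*De.$$
So $e^*De\ge\langle e,\mathbf Ae\rangle$ by (3). By (4) with $\eta=3\theta$, the Hessian has at most $6\theta Ld=d/10$ eigenvalues at most $3\theta$ on the real space $x^\perp$. Hence $D$ has at most $d/20+1$ eigenvalues at most $3\theta$.

Next, $\hat D=D+(\hat\lambda-\lambda)+4\Delta$. The number of eigenvalues of $4\Delta$ of magnitude above $\theta$ is at most $C\kappa^2/\theta^2\le CL^3d/\beta^5$. This is at most $d/10$ when $C_0$ is large. The min–max principle proves the claim.

### Step 3: learning the optimizer modulo $V$

Let $\Lambda$ be the inverse of $\hat D$ on $V^\perp$, extended by zero on $V$. Then $\|\Lambda\|\le1/\theta$, and $Q=\Lambda\hat D$ is the projector onto $V^\perp$. Define the Newton step
$$b=\tfrac12(w+r^\dagger),\qquad y=Qr+\Lambda\big(2M[r,b]\,r+Zr-\hat\lambda r\big).$$
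The column $y$ has charge 1 and degree $O(\beta)$.

At $x$ we have $b=x^*+u'/2$. By the symmetry of $M$,
$$M[r,b]r=M[x,b]x+2M[x,b]u+M[u,b]u.$$
Therefore
$$2M[r,b]r=2M_0x+M[x,u']x+4M_0u+\big(2J(u,u')+M[u,u']\big)u.$$
The midpoint $b$ was chosen so that the quadratic terms combine into $J(u,u')$.

Now use the Lagrange condition and $4M_0+Z-\hat\lambda=4\Delta-\hat D$. The term $Qu$ cancels against $\Lambda\hat Du$, leaving
$$y=y_0+\Lambda\Big(M[x,u']x+\big(4\Delta+2J(u,u')+M[u,u']\big)u\Big),$$
where $y_0=Qx+(\lambda-\hat\lambda)\Lambda x$. Note that $|y_0-Qx|\le\delta$.

By (R3) and (R4), $M[x,u']x\lesssim_2\beta^{-1}$. By (R2) and Lemma 8, the other term is $\lesssim_2\kappa\beta^{-2}$. Thus
$$y-y_0\ \lesssim_2\ \theta^{-1}\big(\beta^{-1}+\sqrt{Ld}\;\beta^{-9/2}\big)\ \le\ C.$$
This is the step that requires $\beta\approx d^{1/9}$.

We also need to bound the row
$$y^\dagger=r^\dagger Q+\big(2r^\dagger M[b^\dagger,r^\dagger]+r^\dagger Z-\hat\lambda r^\dagger\big)\Lambda.$$
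Its constant term is $y_0^*$. Both $r^\dagger-x^*$ and $b^\dagger-x=(\xi+u)/2$ are $\lesssim\beta^{-1}$. So (R1) gives $y^\dagger-y_0^*\lesssim\theta^{-1}\beta^{-1}\le C$.

By (R2), the estimator $yy^\dagger$ is $\lesssim_2 1$. Its degree is $O(\beta)\le t/4$, so (6) gives $V_t(yy^\dagger,x)\le C$. Lemma 5, with $R=4$ and $\gamma=\delta^2/C$, lists a Hermitian $X$ with $\|X-y_0y_0^*\|_2\le\delta^2$. A unit top eigenvector $e$ of $X$ satisfies
$$|e^*y_0|^2\ge\lambda_{\max}(X)-\delta^2\ge|y_0|^2-2\delta^2.\tag{10}$$

The algorithm outputs every subspace $U=V+\mathbb Ce$ obtained in this way whose dimension is at most $d/2$. For the correct choices, $\dim U\le0.15\,d+2\le d/2$, and
$${\rm dist}(x,U)\le\delta+\sqrt2\,\delta\le3\delta.$$
Let $x'$ be the normalized projection of $x$ onto $U$. Then
$$|p_M(x)-p_M(x')|\le2\|xx^*-x'x'^*\|_1=4\,{\rm dist}(x,U)\le12\delta.$$

Both uses of Lemma 5 cost $\exp(t\cdot{\rm poly}(\log d,1/\delta))$, and $t=O(L^4d^{4/9})$. This proves Proposition 7, and with it Theorem 1. ∎

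## 7. Proof of Theorem 2

Here we run nonlinear gradient descent inside the estimator. It makes each low-order coefficient of the expansion nearly low-rank.

Let $x$ be a local maximizer of $p_M$ with at most $n$ $\theta$-flat directions. The matrix $A$ of Section 2 satisfies $0\preceq A\preceq4I$. By (3), it has at most $n'=n+1$ eigenvalues below $\theta/2$. Put
$$K=\lceil\log_2d\rceil,\qquad\beta=\lceil8\theta^{-1}\ln(10Kd)\rceil,\qquad\tau=K\beta,\qquad\rho=c/\tau^2,$$
where $c$ is a small absolute constant. With $S=I-A/4$, we can write
$$S^\beta=S'+E,\qquad{\rm rank}\,S'\le n',\qquad\|E\|\le\frac1{10Kd}.\tag{11}$$

**A low-degree polynomial.** Let $\mu=wM[z,w]z$ and $G(z,w)=\mu z-M[z,w]z$. Then $G(x,x^*)=0$, and $wG(z,w)=0$ whenever $wz=1$.

Let $G_2(z,w;h)$ be the part of $G(z+h,w)$ of degree at least 2 in $h$. If $wh=0$, then
$$G(z+h,w)=G(z,w)+A(z,w)h+G_2(z,w;h),$$
where
$$A(z,w)=\mu(I-zw)-2M[z,w]+2zwM[z,w],\qquad A(x,x^*)=A.$$

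With a formal scalar $s$, define $h_0=0$ and
$$h_{j+1}=h_j-\tfrac14\big(sG(z,w)+A(z,w)h_j+G_2(z,w;h_j)\big).$$
By induction, $h_j$ has charge 1 and vanishes at $s=0$, and its coefficient of $s^i$ has degree at most $6ij$. For $s=1$ and $wz=1$, induction also gives $wh_j=0$, so the points $z_j=z+h_j$ satisfy
$$z_{j+1}=z_j-G(z_j,w)/4.$$

For complex $|s|\le2$, let $a_j=\|h_j\|_\rho$. Since $\|S\|\le1$, rule (R1) gives
$$a_{j+1}\le a_j+C(\rho+\rho a_j+a_j^2)\qquad\text{as long as }a_j\le1.$$
For small $c$, it follows that $a_j\le3C\rho j\le1$ for all $j\le\tau$. The same argument applies to $h_j^\dagger$, with $\dagger$ taken coefficientwise in $s$. By Cauchy's estimate, the coefficients of $s^i$ in $h_\tau$ and in $h_\tau^\dagger$ have norm at most $2^{-i}$.

Let $y$ be $z$ plus the sum of the coefficients of $s^1,\dots,s^K$ in $h_\tau$. This is a known polynomial of charge 1 and degree at most $6K\tau$. It satisfies
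$$y(x,x^*)=x,\qquad\|y^\dagger\|_\rho\le2,\qquad\|y-z_\tau\|_\rho\le1/d.\tag{12}$$

**Removing the contracted directions.** Let $\Phi$ be the $\beta$-fold iterate of the polynomial map
$$u\mapsto Su-G_2(x,x^*;u)/4.$$
In the expansion at $x$, we have $z_\tau=x+\Phi^K(\xi)$. Put $\tilde\Phi(u)=\Phi(u)-Eu$. Its linear part is $S'$.

On expansions of norm at most $3\rho$, a single step is $(1+C\rho)$-Lipschitz and fixes 0. For small $c$, both $\Phi$ and $\tilde\Phi$ are therefore $2^{1/K}$-Lipschitz on expansions of norm at most $2\rho$. Their first $K$ iterates of $\xi$ stay in that ball. Writing $\tilde u=\tilde\Phi^K(\xi)$, we get from (11)
$$\|\tilde u\|_\rho\le2\rho,\qquad\|\Phi^K(\xi)-\tilde u\|_\rho\le4K\rho\|E\|\le1/d.\tag{13}$$

**Ranks of the coefficients.** For $a\ge1$, define
$$f(a)=n'+\sum_{m\ge2}\ \sum_{\substack{a_1+\dots+a_m=a\\ a_1,\dots,a_m\ge1}}f(a_1)\cdots f(a_m).$$
For $i\ge a$, the $a$-th coefficient of $\tilde\Phi^i(\xi)$ has rank at most $f(a)$. This follows by induction on $a$. In the last application of $\tilde\Phi$, the linear part contributes rank at most $n'$. Every other term factors through a tensor product of coefficients of $\tilde\Phi^{i-1}(\xi)$, of orders $a_1,\dots,a_m<a$.

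Put $\zeta=1/(20n')$. The partial sums $\Sigma_b=\sum_{a\le b}f(a)\zeta^a$ satisfy
$$\Sigma_b\le\frac1{19}+\frac{\Sigma_{b-1}^2}{1-\Sigma_{b-1}}.$$
By induction $\Sigma_b\le1/10$. Hence $f(a)\le(20n')^a$.

Let $\rho'=\rho/(5\sqrt{n'})$. For $a\le K$, the rank bound gives $\rho'^a\|\tilde u_a\|_2\le\rho^a\|\tilde u_a\|$. For $a>K$ the same inequality holds, because the rank is at most $d$ and $\sqrt d\le5^K$. So $\|\tilde u\|_{2,\rho'}\le2\rho$. Combining this with (12), (13) and (R3),
$$\|y\|_{2,\rho'}\le1+2\rho+2/\sqrt d\le C.$$

**Conclusion.** By (R2), the estimator $F=yy^\dagger$ has $\|F\|_{2,\rho'}\le C$. Its value at $x$ is $xx^*$, and its degree is at most $12K\tau$. Take
$$t=\lceil12K\tau/\rho'^2\rceil=(n+1)\,{\rm poly}(\log d,1/\theta).$$
Then $a/t\le\rho'^2$ for every order $a$ that occurs, so $V_t(F,x)\le C$.

Neither $F$ nor $t$ depends on $x$. Lemma 5 thus gives a single list that contains, for every such $x$, a matrix within $\varepsilon/2$ of $xx^*$. As in (10), its top eigenvector $e$ has $|e^*x|^2\ge1-\varepsilon$. ∎

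### Proof of Corollary 3

(a) Let $x$ have no $\theta$-flat direction, and let $u\perp x$ be a unit vector. The function $\varphi(s)=p_M(x\cos s+u\sin s)$ is a trigonometric polynomial of degree at most 4, bounded by 1. So $|\varphi'''|\le64$ by Bernstein's inequality. Also $\varphi'(0)=0$, and $\varphi''(0)\le-4\theta$ by (2). Hence no other critical point lies within angle less than $\theta/8$ of $x$. Apply Theorem 2 with $n=0$ and $\varepsilon=\theta^2/300$. Each listed vector is then close to at most one such maximizer, up to phase.

(b) Compute the accepting operator $W$ in exponential time, and pass to $M$ by (1). For unit $a,b$,
$$p_M(a\cos s\oplus b\sin s)=\tfrac12\sin^2(2s)\,(a\otimes b)^*W(a\otimes b).$$
So the promised witness pair gives a local maximizer $(a\oplus b)/\sqrt2$ of $p_M$. Apart from the two real directions of relative weight and relative phase, the two Hessian forms agree up to a constant factor. Theorem 2 therefore applies with $n$, $1/\theta$, $1/\varepsilon$ and $\log d$ all polynomial in the input length.

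Let $c_1>c_2$ be the completeness and soundness, and take $\varepsilon=(c_1-c_2)^2/300$. Accept if some listed vector has $p_M>(c_1+c_2)/4$. Such a vector exists on yes-instances, because its value is within $4\sqrt\varepsilon$ of that of the witness. On no-instances, $p_M\le c_2/2$ everywhere. ∎
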